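\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem,hyperref}
\setlist[enumerate]{label=\textnormal{({\roman*})},ref={\roman*}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}

\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\Rb}{\mathbb{R}}
\newcommand{\eb}{\mathbf{e}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Zc}{\mathcal{Z}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sgn}{sgn}

\title{The scaling limit of rotor walk from aligned rotors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Release $n$ particles in turn from the origin of $\Zb^2$, with all rotors initially aligned, and let each perform rotor walk until it escapes to infinity.
We prove that the final rotor configuration, scaled by $1/n$, converges almost everywhere to an explicit pattern built from a tiling of a square by infinitely many squares.
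This answers a question of Florescu, Ganguly, Levine, and Peres (2014) and confirms a prediction of Dandekar and Dhar (2014).
We also find the number of visits to the origin up to an error $o(n)$.
\end{abstract}

\maketitle

\section{Introduction}\label{section: intro}

Consider the square lattice $\Zb^2$, with origin $o$ and standard basis $\eb_1,\eb_2$.
In a \emph{rotor walk}~\cite{WLB96,PDDK96}, every vertex carries an arrow, its \emph{rotor}, which points to one of the four neighbors.
A particle at $x$ turns the rotor at $x$ counterclockwise by a right angle and then steps in the direction of that rotor.

One way to compare rotor walk with simple random walk is to count escapes.
Release $N$ particles from $o$, one after another and without resetting the rotors, and stop each one if it comes back to $o$.
Let $I(N)$ be the number that never come back.
Schramm~\cite{HP10} proved that, on any graph, $\limsup I(N)/N$ is at most the escape probability of simple random walk, and Chan~\cite{Cha20} showed that some initial configuration always attains this bound.

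On $\Zb^2$ the bound is zero.
For independent uniform initial rotors the walk is in fact recurrent, by a recent theorem of Bou-Rabee and Peres~\cite{BP26}.
If the rotors are initially \emph{aligned}, however, infinitely many particles escape.
Holroyd and Propp~\cite{HP10} observed this, and their simulations showed that the particles leave an intricate pattern behind.
Angel and Holroyd~\cite{AH12} asked for the growth rate of $I(N)$ in this case.
Florescu, Ganguly, Levine, and Peres~\cite{FGLP14} proved that it has order $N/\log N$, with upper constant $\pi/2$.

From now on all rotors initially point south.
Let $n$ particles in turn walk from $o$ until they escape to infinity, without being stopped at $o$.
We write $u_n(x)$ for the total number of exits from $x$, and $\rho_n(x)$ for the final direction of the rotor at $x$.
Florescu et al.\ asked whether $\rho_n(nz)$ has a limit as $n\to\infty$.
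(Their conventions differ from ours by a reflection and one turn of the rotors.)
Dandekar and Dhar~\cite{DD14} saw in simulations that the pattern is a tiling by squares.
Taking the observed arrangement of the squares as input, they computed the sizes of the squares and the limit of $u_n/n$ by the method of Brooks, Smith, Stone, and Tutte~\cite{BSST40}.
They also gave numerical evidence that the fluctuations of the pattern are bounded.
To our knowledge, the existence of a limit has not been proved before, even in the weak-$*$ sense established for the abelian sandpile in~\cite{PS13}.

In this paper we prove pointwise convergence to the predicted pattern, which we now describe.
Let $a$ be the \emph{potential kernel} of $\Zb^2$.
It has the symmetries of the lattice, and it satisfies $a(o)=0$, $\sum_{x'\sim x}(a(x')-a(x))=4\cdot\one\{x=o\}$, and
\begin{equation}\label{equation: kernel}
a(x)=\frac2\pi\log|x|+\frac{2\gamma+\log 8}{\pi}+O(|x|^{-2}),
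\end{equation}
where $\gamma$ is Euler's constant~\cite[Theorem~4.4.4]{LL10}.
We identify edges with their midpoints and faces with their centers, and we orient edges east or north.
For an edge $e=(x\to x')$, put $J(e):=(a(x')-a(x))/4$.

A \emph{cell} is a vertex or a face.
The letter $p$ will denote a vertex, and $q$ a face.
Each cell $c$ is incident with two horizontal edges $c_1^\pm$ and two vertical edges $c_2^\pm$:
\[
p_1^\pm:=p\pm\tfrac12\eb_1,\quad p_2^\pm:=p\pm\tfrac12\eb_2,\qquad
q_1^\pm:=q\pm\tfrac12\eb_2,\quad q_2^\pm:=q\pm\tfrac12\eb_1.
\]
Let $S_c$ be the closed rectangle whose $k$-th coordinate runs between $J(c_k^-)$ and $J(c_k^+)$, and let $\ell_c:=J(c_1^+)-J(c_1^-)$.
Then $S_o$ is $Q:=[-\frac14,\frac14]^2$.
The other $S_c$ are squares of side $|\ell_c|$, and those with $\ell_c\ne0$ tile $Q\setminus\{o\}$ (Lemma~\ref{lemma: tiling}).
For example, the four corner squares have side $\frac12-\frac1\pi$.

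Cut each of these squares into two triangles along its diagonal of slope $\sgn\ell_c$, and define a direction $\rho_\infty$ on the triangles by the following table.
\begin{center}
\medskip
\begin{tabular}{c|cc|cc}
 & \multicolumn{2}{c|}{slope $+1$} & \multicolumn{2}{c}{slope $-1$}\\
 & above & below & above & below\\ \hline
$c$ is a vertex & south & north & west & east\\
$c$ is a face & west & east & north & south
\end{tabular}
\medskip
\end{center}
Outside $Q$, let $\rho_\infty$ be east on the half-strip $\{z_1>\frac14,\ -\frac14<z_2<\frac34\}$, north on the triangle $\{z_1<\frac14,\ \frac14<z_2<z_1+\frac12\}$, and south elsewhere.
By a \emph{diagonal} we mean one of the cuts above or the hypotenuse of this last triangle.

Let $\Zc$ consist of $0$, $\frac34$, and all the values $J(e)$.
This set accumulates only at $0$.
Let $\Nc$ be the union of the diagonals and the lines $z_k=s$ with $k\in\{1,2\}$ and $s\in\Zc$.
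It is a closed set of measure zero.

\begin{theorem}\label{theorem: pattern}
For every $\delta>0$ there is a constant $C$ such that, for all sufficiently large $n$,
\[ \rho_n(x)=\rho_\infty(x/n) \]
whenever $|x_1|,|x_2|\ge\delta n$ and $x$ is at distance at least $C$ from $n\Nc$.
In particular, $\rho_n(\lfloor nz\rfloor)\to\rho_\infty(z)$ for every $z\notin\Nc$.
\end{theorem}

For a direction $d$, let $d^\perp$ be $d$ turned clockwise by a right angle.
Where $\rho_\infty=d$, put $\theta:=(d+d^\perp)/2$.
Define a $\Zb^2$-valued function $P$ by setting $P:=p$ on $S_p$ for $p\neq o$, $P:=q-\theta$ on $S_q$, and $P:=o$ outside $Q$.
On a common boundary any of the adjacent values may be used.

\begin{theorem}\label{theorem: visits}
The following hold as $n\to\infty$.
\begin{enumerate}
\item For every $\delta>0$, uniformly over $|x_1|,|x_2|\ge\delta n$,
\[ u_n(x)=n\,a(P(x/n))-4P(x/n)\cdot x+O(1). \]
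\item The number of visits to the origin is
\[ u_n(o)=\frac{2n}{\pi}\Big(\log\frac{4n}{\pi}+2\gamma-1\Big)+o(n). \]
Consequently,
\[ I(N)=\frac{\pi}{2}\cdot\frac{N}{\log N-\log\log N+\log 2+2\gamma-1+o(1)}. \]
\end{enumerate}
\end{theorem}

Theorem~\ref{theorem: pattern} is proved by finding an exact self-duality.
After a correction for the winding of the rotors, $u_n/4$ is the voltage in an electrical network whose edges obey a staircase version of Ohm's law.
The currents in this network, read as coordinates, define a tiling, and this tiling carries a second solution of the same network.
Thus the currents near the origin determine the picture at scale $n$, and these currents are $nJ+O(1)$.

Several ingredients have earlier sources.
The use of winding follows the height functions of~\cite{KPW00}.
Our passage from rotors to an orientation of the edges is a relative of Bernardi's bijection~\cite{Ber08}, whose connection with planar rotor walk was proved in~\cite{BW18}.
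Lemma~\ref{lemma: exchange} is a standard fact about monotone networks~\cite{Min60}, and formula~\eqref{equation: extremal} is Thurston's description of extremal height functions~\cite{Thu90}.

\section{Proof of Theorem~\ref{theorem: pattern}}

We write $u:=u_n$ and $\rho:=\rho_n$.
Let $d_k$ be the unit vector at angle $k\pi/2$, so that $\rho(x)=d_{u(x)-1}$.
An \emph{edge function} $\varphi$ is extended to reversed edges by antisymmetry, and $\dv\varphi(x):=\sum_{x'\sim x}\varphi(x\to x')$.
Constants may depend on $\delta$ and on the cells under consideration, but never on $n$.

\subsection{A staircase network}

The \emph{branch} of $x$ is the path that starts at $x$ and follows the final rotors.

\begin{lemma}\label{lemma: far}
Every particle escapes to infinity.
There is a box $B=[-L,L]^2$ outside of which $u=0$, except on $n$ half-rows $\{x_1>L,\ x_2=r_j\}$ with $|r_j|\le L$, where $u=1$.
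Every branch is self-avoiding and eventually runs straight south or straight east.
\end{lemma}

\begin{proof}
Assume the first two claims for $n-1$ particles.
Suppose that the next particle leaves the half-strip $\{x_1\le L,\ |x_2|\le L\}$.
If it leaves vertically, it enters an unvisited row and runs east forever.
If it enters column $L+1$, it moves north until it finds an unused half-row, and then runs east forever.
In both cases the first two claims hold for $n$ particles.

Suppose instead that it stays in the half-strip.
Then it visits no vertex infinitely often, since such a vertex would send it to every neighbor infinitely often.
Take the highest row in which it visits infinitely many vertices.
Far to the west, each of these vertices is exited only once, because a second exit leads to the row above.
Each such visit is therefore followed at once by the unique visit to the eastern neighbor.
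The visiting times then decrease without bound as we go west, which is absurd.

Finally, an unvisited vertex points south, and a visited vertex points to a vertex whose last exit is later than its own.
So the rotors contain no cycle, and the last claim follows from the second.
\end{proof}

Let the \emph{label} $y(x,k)$ be the least integer that is at least $u(x)$ and congruent to $k$ modulo $4$.
The four labels at $x$ are consecutive integers, and the largest belongs to the direction $\rho(x)$.
Put
\[ g(x\to x+d_k):=\tfrac14\big(y(x,k)-y(x+d_k,k+2)\big). \]
For $0\le k\le3$, there are $(y(x,k)-k)/4$ exits from $x$ in direction $d_k$.
So on an edge oriented east or north, $g+\frac12$ is the net number of crossings.
Hence $g$ takes values in $\Zb+\frac12$, and $\dv g=n\one_o$.
Outside $B$ we have $g=\frac12$ along the $n$ half-rows and $g=-\frac12$ on all other edges.

\begin{lemma}\label{lemma: clockwise}
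The sum of $g$ around a simple clockwise cycle of length $m\ge4$ is at most $m/2-1$.
\end{lemma}

\begin{proof}
Suppose that the cycle turns by $\tau\in\{-1,0,1\}$ counterclockwise right angles at $x$.
The label at $x$ of the forward direction minus that of the backward direction is at most $3$ and is congruent to $\tau+2$, so it is at most $\tau+2$.
These differences add up to four times the sum of $g$, and the turns add up to $-4$.
\end{proof}

For a function $V$ on $\Zb^2$, write $t_V(x\to x'):=V(x)-V(x')$.
Let
\[ \Gamma:=\big\{(s,t)\in\Rb^2 \ \big|\ |s-t|\le\tfrac12,\text{ and }s\in\Zb+\tfrac12\text{ or }t\in\Zb\big\}. \]
This is an increasing staircase, and $\Gamma=-\Gamma$.
A \emph{solution} is a pair $(V,\varphi)$ in which $V:\Zb^2\to\Rb$ has finite support, $\dv\varphi=n\one_o$, and $(\varphi(e),t_V(e))\in\Gamma$ for every edge $e$.

\begin{lemma}\label{lemma: exchange}
If $(V,\varphi)$ and $(V',\varphi')$ are solutions, then so is $(V,\varphi')$.
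\end{lemma}

\begin{proof}
We have
\[ \sum_e(\varphi-\varphi')(e)\,(t_V-t_{V'})(e)=\sum_x(V-V')(x)\,\dv(\varphi-\varphi')(x)=0. \]
Each term on the left is nonnegative because $\Gamma$ is increasing.
So on every edge $\varphi=\varphi'$ or $t_V=t_{V'}$.
\end{proof}

Consecutive rotors on a branch are never opposite.
Hence there is a unique $\alpha:\Zb^2\to\Zb$ such that $\rho(x)=d_{\alpha(x)}$, $|\alpha(x)-\alpha(x+\rho(x))|\le1$, and $\alpha=u-1$ far along every branch.
Define
\[ U:=\tfrac14(u-1-\alpha),\qquad t:=t_U,\qquad \eps:=g-t. \]
The function $U$ is integer valued.
The \emph{reduced labels} $A(x,k):=y(x,k)-4U(x)$ at $x$ are the numbers $\alpha(x)+1,\dots,\alpha(x)+4$, and
\begin{equation}\label{equation: reduced}
4\eps(x\to x+d_k)=A(x,k)-A(x+d_k,k+2).
\end{equation}

\begin{proposition}\label{proposition: network}
The function $\eps$ takes only the values $\pm\frac12$, and it equals $\frac12$ on every rotor edge $x\to x+\rho(x)$.
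The pair $(U,g)$ is a solution, and $U\le V$ for every solution $(V,\varphi)$.
Moreover, $U(-x)=U(x)$.
\end{proposition}

\begin{proof}
Let $x'=x+d_k$.
If $x\to x'$ is a rotor edge, the two reduced labels in \eqref{equation: reduced} are $\alpha(x)+4$ and $\alpha(x)+2$, so $\eps=\frac12$.

Suppose that neither $x\to x'$ nor its reverse is a rotor edge.
Write $A(x,k)=\alpha(x)+j$ and $A(x',k+2)=\alpha(x')+j'$, where $j,j'\in\{1,2,3\}$.
Let $\beta,\beta'\in\{-1,0\}$ be the eventual values of $\alpha$ on the branches of $x$ and $x'$.
Consider the path that comes from infinity backward along the branch of $x$, steps to $x'$, and leaves along the branch of $x'$.
Its total turning, measured in right angles, is
\[ (\alpha(x)-\beta)+(j-2)+(2-j')+(\beta'-\alpha(x'))=4\eps(x\to x')+\beta'-\beta. \]
The two branches may merge, but they cannot cross.
After pulling their common part slightly apart, we get a simple curve with two straight ends.
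By the theorem of turning tangents, such a curve turns by at most two right angles in total.
Thus $|4\eps|\le3$, and so $\eps=\pm\frac12$.

If $x$ lies west, east or south of $B$, then its branch avoids $B$, and $U(x)=0$.
On a row north of $B$ we have $g=-\frac12$ and hence $t\le0$.
So $U$ is monotone along that row and vanishes on it.
Therefore $(U,g)$ is a solution.

If $(V,\varphi)$ is a solution, then so is $(V,g)$, and thus $t_V\ge g-\frac12=t$ on rotor edges.
Summing along the branch of $x$ gives $V(x)\ge U(x)$.
The map $x\mapsto-x$ preserves the set of solutions, so it fixes the smallest function $U$.
\end{proof}

Note that $t(e)$ is a nearest integer to $g(e)$, and that $\sum_e g(e)t_V(e)=nV(o)$.
So $U$ is the smallest minimizer of $\frac12\sum_e t_V(e)^2-nV(o)$ over finitely supported $V:\Zb^2\to\Zb$.
In this sense it is an integer-valued Green function.

\begin{proposition}\label{proposition: green}
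There is an absolute constant $C$ such that, for all $p\in\Zb^2$,
\[ \big|U(o)-U(p)-\tfrac n4a(p)\big|\le C|p|. \]
In particular, $t(e)$ and $g(e)$ both equal $nJ(e)+O(1)$ for every fixed edge $e$.
\end{proposition}

\begin{proof}
Put $K(x):=a(x-p)+a(x+p)-2a(x)$.
Since $U$ has finite support and $\dv t=n\one_o-\dv\eps$, summation by parts gives
\begin{align*}
U(p)+U(-p)-2U(o)&=-\frac14\sum_xK(x)\dv t(x)\\
&=-\frac n2a(p)+\frac14\sum_xK(x)\dv\eps(x).
\end{align*}
The left side equals $2(U(p)-U(o))$.

A function that is harmonic and bounded by $1$ in a ball of radius $r$ has differences of size $O(1/r)$ at the center~\cite[Theorem~1.7.1]{Law91}.
Iterating this and using \eqref{equation: kernel}, we see that the $j$-th differences of $a$ at $x$ are $O((1+|x|)^{-j})$.
So $K(x)=O(|x|^{-2})$ for fixed $p$, and the last sum equals $\sum_et_K(e)\eps(e)$.
The edges with $|e|\le4|p|$ contribute $O(|p|)$ to this sum.
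On the other edges $t_K(e)=O(|p|^2|e|^{-3})$, so they also contribute $O(|p|)$.
\end{proof}

\subsection{The dual solution}

For an edge function $\varphi$, let $R_c[\varphi]$ be the open rectangle whose $k$-th coordinate runs between $\varphi(c_k^-)$ and $\varphi(c_k^+)$.
Given also a point $z$, put $h(e):=\one\{\varphi(e)>z_k\}$ for each edge $e$ parallel to $\eb_k$, and define
\[ D_c^k:=h(c_k^+)-h(c_k^-),\qquad \bar h_c^k:=\tfrac12\big(h(c_k^+)+h(c_k^-)\big),\qquad \chi_c:=D_c^1D_c^2. \]
Then $\chi_c=\pm1$ if $z\in R_c[\varphi]$, and $\chi_c=0$ if $z$ is outside the closed rectangle.

\begin{lemma}\label{lemma: summation}
Suppose that $h$ equals a constant $h_\infty$ on all but finitely many horizontal edges.
Then
\begin{gather}
\sum_q\chi_q=\sum_p\chi_p,\label{equation: degree}\\
\sum_qq_1\chi_q-\sum_pp_1\chi_p=-\sum_qD_q^1\bar h_q^2=\sum_pD_p^2(\bar h_p^1-h_\infty).\label{equation: moment}
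\end{gather}
The same holds with the two coordinates exchanged.
\end{lemma}

\begin{proof}
Subtract $h_\infty$ from $h$ on the horizontal edges, so that all sums below are finite.
A \emph{corner} consists of a vertex $p$ and a face $q=p+\frac12(\sigma_1,\sigma_2)$, where $\sigma_k=\pm1$.
Let $e$ and $e'$ be the horizontal and vertical edges incident with both $p$ and $q$.
When the products defining $\chi_p$ and $\chi_q$ are expanded, this corner contributes $\sigma_1\sigma_2h(e)h(e')$ to each.
This proves \eqref{equation: degree}.
It also shows that the left side of \eqref{equation: moment} is the sum of $\frac12\sigma_2h(e)h(e')$ over all corners.
Grouping the corners by faces or by vertices gives the other two expressions.
\end{proof}

\begin{lemma}\label{lemma: tiling}
The rectangles $S_c$ with $c\neq o$ and $\ell_c\ne0$ are squares with disjoint interiors, and their union is $Q\setminus\{o\}$.
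Only finitely many of them meet any set bounded away from $o$.
\end{lemma}

\begin{proof}
The difference $J(c_2^+)-J(c_2^-)$ equals $\ell_c$ for a face, because $J$ is a gradient.
It equals $-\ell_c$ for a vertex $c\ne o$, because $a$ is harmonic there.
So the $S_c$ are squares.
Take $\varphi=J$ and a point $z$ with no coordinate in $\Zc$.
Then $\chi_q\ge0$, and $\chi_p\le0$ for $p\ne o$.
Since $J\to0$ at infinity, \eqref{equation: degree} applies and gives $\sum_{c\ne o}|\chi_c|=\one_Q(z)$.
The decay of $J$ also gives the last claim.

It remains to see that no square contains $o$.
The function $a(x+\eb_1)-a(x)$ is odd under the reflection in $x_1=-\frac12$, and it is positive for $x_1\ge0$ by the maximum principle.
So $J$ never vanishes, and $o$ lies on no side of a square.
It lies in no interior because $S_{-c}=-S_c$.
\end{proof}

We now build a similar tiling from $(U,g)$.
Put $\mu:=(g+t)/2$ and $R_c:=R_c[\mu]$.
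The values of $\mu$ are odd multiples of $\frac14$, so no edge midpoint lies on the boundary of any $R_c$.
By Proposition~\ref{proposition: green}, for fixed $c$ the sides of $R_c$ are within $O(1)$ of those of $nS_c$.
We take $n$ so large that $\mu(o_k^-)<0<\mu(o_k^+)$ for $k=1,2$.

Let $\varphi_c:=g$ if $c$ is a vertex, and $\varphi_c:=t$ if $c$ is a face.
Let $m^c$ be the center of $R_c[\varphi_c]$, and put $\lambda_c^k:=\varphi_c(c_k^+)-\varphi_c(c_k^-)$.
These are integers, only finitely many are nonzero, and
\[ \lambda_p^1=-\lambda_p^2\quad(p\ne o),\qquad \lambda_q^1=\lambda_q^2. \]

\begin{proposition}\label{proposition: dual}
Every edge midpoint in $R_o$ lies in exactly one rectangle $R_c$ with $c\ne o$, and this cell has $\lambda_c^1\neq0$.
The other edge midpoints lie in no $R_c$.
There is a solution $(\hat U,\hat g)$ with the following values, where $\hat t:=t_{\hat U}$, the edge $z$ is parallel to $\eb_k$, and $j:=3-k$.
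\begin{enumerate}
\item If $z\in R_p$ with $p\ne o$, then $\hat t(z)=p_k$ and $\hat g(z)=p_k+(z_k-m^p_k)/\lambda_p^k$.
\item If $z\in R_q$, then $\hat g(z)=q_k$ and $\hat t(z)=q_k+(z_j-m^q_j)/\lambda_q^j$.
\item If $z\notin R_o$, then $\hat t(z)=0$. Moreover, $\hat g(z)=\frac12\sgn z_k$ if $\mu(o_j^-)<z_j<\mu(o_j^+)$, and $\hat g(z)=0$ otherwise.
\end{enumerate}
\end{proposition}

\begin{proof}
We write the proof for a horizontal edge $z$, so that $z_1\in\Zb+\frac12$ and $z_2\in\Zb$.
Vertical edges are treated by exchanging the coordinates, with one difference noted below.
Define $h$ from $\mu$ and $z$.
Since $|\mu|=\frac14$ far away, Lemma~\ref{lemma: summation} applies with $h_\infty=\one\{z_1<0\}$.

The number $\mu(e)$ is at distance $\frac14$ from both $g(e)$ and $t(e)$.
So an integer lies on the same side of $\mu(e)$ as of $g(e)$, and a half-integer lies on the same side of $\mu(e)$ as of $t(e)$.
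Hence $D_p^2=0$ if $\lambda_p^2=0$, and $D_q^1=0$ if $\lambda_q^1=0$.
If $\lambda_c^k\ne0$, then $D_c^k\in\{0,\sgn\lambda_c^k\}$.
Thus $\chi_q\ge0$, and $\chi_p\le0$ for $p\ne o$.
The first two claims now follow from \eqref{equation: degree}.
Let $X(z)$ be the common value in \eqref{equation: moment}.
It equals $c_1$ if $z\in R_c$ with $c\ne o$, and it equals $0$ if $z\notin R_o$.

For $\lambda_c^k\ne0$, let $\Lambda_c^k(s)$ be the proportion of the interval between $\varphi_c(c_k^-)$ and $\varphi_c(c_k^+)$ that lies above $s$.
Omitting the cells with $\lambda_c^1=0$, define
\begin{align*}
\hat U(x)&:=-\sum_q\lambda_q^1\,\Lambda_q^1(x_1)\,\Lambda_q^2(x_2),\\
\hat g(z)&:=\sum_{p\ne o}D_p^2\,\Lambda_p^1(z_1)+\frac12D_o^2-h_\infty\sum_pD_p^2.
\end{align*}

We first compute $\dv\hat g$ at a vertex $x$.
The number $D_p^2$ depends only on the row, and $D_p^1$ only on the column.
Also $\Lambda_p^k(x_k+\frac12)-\Lambda_p^k(x_k-\frac12)=-D_p^k/\lambda_p^k$, where $D_p^k$ is evaluated at $x$.
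So the cell $p\ne o$ contributes $-D_p^1D_p^2(1/\lambda_p^1+1/\lambda_p^2)=0$.
The term involving $D_o$ contributes nothing.
For a horizontal edge, $\sum_pD_p^2$ telescopes to $0$ along each column.
For a vertical edge, the corresponding sum $\sum_pD_p^1$ telescopes to $n\one\{z_1=0\}$, because of the $n$ half-rows.
So the last term equals $-n$ on the vertical edges below $o$ and vanishes elsewhere.
Hence $\dv\hat g=n\one_o$.

Next we compute the values.
We have $\hat t(z)=-\sum_qD_q^1\Lambda_q^2(z_2)$.
Subtracting the two expressions for $X$ in \eqref{equation: moment} gives
\begin{align*}
\hat t(z)-X(z)&=\sum_qD_q^1\big(\bar h_q^2-\Lambda_q^2(z_2)\big),\\
\hat g(z)-X(z)&=\sum_{p\ne o}D_p^2\big(\Lambda_p^1(z_1)-\bar h_p^1\big)+D_o^2\big(\tfrac12-\bar h_o^1\big).
\end{align*}
Let $\lambda_c^k\neq0$.
The coordinates of $z$ and the values of $\varphi_c$ lie in $\frac12\Zb$, and $|\mu-\varphi_c|=\frac14$.
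So if $D_c^k=0$, then $\Lambda_c^k(z_k)=\bar h_c^k$.
If $D_c^k\ne0$, then
\[ \bar h_c^k=\tfrac12,\qquad \Lambda_c^k(z_k)=\tfrac12-(z_k-m^c_k)/|\lambda_c^k|\in[0,1]. \]
Thus only a cell whose rectangle contains $z$ contributes to the two sums, and the term involving $D_o$ vanishes inside $R_o$.
This gives (i)--(iii), with the fractions in $[-\frac12,\frac12]$.
In each case $(\hat g(z),\hat t(z))\in\Gamma$.
Finally, $\hat U$ vanishes far to the northeast and $\hat t=0$ outside $R_o$, so $\hat U$ has finite support.
\end{proof}

\begin{lemma}\label{lemma: local}
For every $\delta>0$ there is an $M$ such that, for large $n$, every edge midpoint $z\in R_o$ with $|z|_\infty\ge\delta n$ lies in some $R_c$ with $0<|c|\le M$.
\end{lemma}

\begin{proof}
Choose $M$ so that $|J(e)|<\delta/2$ for $|e|\ge M-1$.
Replace $\mu$ by $0$ on the edges with $|e|>M+1$.
The rectangles with $|c|\le M$ do not change.
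By Proposition~\ref{proposition: green}, for large $n$ all the others now lie in $(-\delta n,\delta n)^2$.
Apply \eqref{equation: degree} to the modified function.
\end{proof}

By Lemma~\ref{lemma: exchange}, $(\hat U,g)$ and $(U,\hat g)$ are solutions.
In particular, $g$ and $t$ are bounded on $\{|z|_\infty\ge\delta n\}$.
Define the \emph{region} of a cell $c\ne o$ with $\ell_c\ne0$ to be $S_c$, and the region of $o$ to be the closure of $\Rb^2\setminus Q$.
Consider an edge parallel to $\eb_k$ that lies in $n$ times the region of $c$, at distance more than a suitable constant from the boundary.
On such an edge,
\begin{equation}\label{equation: rigid}
\begin{aligned}
&t=c_k,\quad g=c_k\pm\tfrac12 &&\text{if $c$ is a vertex;}\\
&g=c_k,\quad t=c_k\pm\tfrac12 &&\text{if $c$ is a face.}
\end{aligned}
\end{equation}
Indeed, for $c\ne o$ the fractions in Proposition~\ref{proposition: dual} lie strictly between $-\frac12$ and $\frac12$, and this forces $t=p_k$ or $g=q_k$.
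For $c=o$, every vertex outside $R_o$ starts a ray on which $\hat g=0$.
Then $t=0$ on that ray, so $U=0$ outside $R_o$.

\subsection{The limit up to bounded error}

Let $\psi$ be the \emph{stream function} of $g$.
It is defined on faces by requiring that $g(e)$ be the value of $\psi$ on the left of $e$ minus the value on the right.
Up to an additive constant, it is single valued on any simply connected set that avoids $o$.

\begin{lemma}\label{lemma: sides}
Suppose that the regions of two distinct cells share a segment $\Sigma$ of positive length.
Then there is an edge $b=(b_1,b_2)$, incident with both cells, for which the following holds.
\begin{enumerate}
\item If $\Sigma$ is vertical, then $b$ is horizontal and $\Sigma$ lies on the line $z_1=J(b)$. Moving north a distance $r$ along $n\Sigma$ changes $\psi$ by $b_1r+O(1)$ and $-U$ by $b_2r+O(1)$.
\item If $\Sigma$ is horizontal, then $b$ is vertical and $\Sigma$ lies on the line $z_2=J(b)$. Moving east a distance $r$ along $n\Sigma$ changes $\psi$ by $-b_2r+O(1)$ and $-U$ by $b_1r+O(1)$.
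\end{enumerate}
\end{lemma}

\begin{proof}
We prove (i); the proof of (ii) is the same.
Let $c$ be one of the two cells.
Then $\Sigma$ lies on the side of $S_c$ with abscissa $J(b)$, where $b$ is $c_1^+$ or $c_1^-$.
Consider a line parallel to $n\Sigma$, at a large constant distance from it on the side of $c$.
Along this line, Proposition~\ref{proposition: dual} gives $\hat g=b_1+O(1/n)$ on horizontal edges and $\hat t=b_2+O(1/n)$ on vertical edges, except within $O(1)$ of the ends.
The other cell gives a second line and an edge $b'$.
Between the two lines $\hat g$ is divergence free, $\hat t$ is a gradient, and both are bounded.
Hence $b'=b$.

So the two cells are among the two endpoints of $b$ and the two faces containing $b$.
By \eqref{equation: rigid}, on horizontal edges $g-b_1$ is nonpositive in the region of the left endpoint, nonnegative in that of the right endpoint, and zero in those of the faces.
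Since the cells are distinct, we have $g\le b_1$ along one of our lines and $g\ge b_1$ along the other.
The values of $\psi$ on the two lines differ by $O(1)$, which proves the claim for $\psi$.
Likewise, on vertical edges $t-b_2$ is nonpositive for the lower face, nonnegative for the upper face, and zero for the endpoints.
This proves the claim for $-U$.
\end{proof}

\begin{proposition}\label{proposition: approximation}
There is a continuous function $W$ on $\Rb^2\setminus\{o\}$ that vanishes outside $Q$ and has gradient $-P$.
On each open half-plane bounded by a coordinate axis, there is a continuous function $\Psi$ with $(\partial_2\Psi,-\partial_1\Psi)=P+\theta$.
For every $\delta>0$,
\[ U(x)=nW(x/n)+O(1)\qquad\text{when }|x|_\infty\ge\delta n, \]
and $\psi(x)-n\Psi(x/n)$ has oscillation $O(1)$ on the part of the half-plane at distance at least $\delta n$ from the axis.
\end{proposition}

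\begin{proof}
We treat the regions one at a time and then glue them.

\smallskip\noindent\emph{Squares.}
Let $c\ne o$ have $\ell_c\neq0$.
If $c=p$, then $U$ is affine with gradient $-p$ by \eqref{equation: rigid}, and we put $F(x):=\psi(x)-p_1x_2+p_2x_1$.
If $c=q$, then $g=q$ by \eqref{equation: rigid}, and we put $F(x):=-U(x)-q\cdot x$.
Consider $F$ on the lattice rectangle obtained by trimming $nS_c$ by a constant.
It changes by $\pm\frac12$ between neighbors.
It also has no interior local minimum.
For $c=p$, a local minimum would be a face around which the clockwise sum of $g$ is $2$, contrary to Lemma~\ref{lemma: clockwise}.
For $c=q$, the function $F$ decreases along every rotor edge.
Following decreasing steps to the boundary, we get
\begin{equation}\label{equation: extremal}
F(x)=\min_{v\text{ on the boundary}}\big(F(v)+\tfrac12|x-v|_1\big).
\end{equation}

Let $(\xi_1,\xi_2)$ be coordinates relative to the center of $nS_c$.
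The boundary of $S_c$ is covered by finitely many of the segments in Lemma~\ref{lemma: sides}.
That lemma gives $F=\mathrm{const}+\xi_1\xi_2/(n\ell_c)+O(1)$ on the boundary.
Up to $O(1)$, the minimum in \eqref{equation: extremal} is therefore attained at one of the two corners where $F$ is lowest.
Hence
\[ F=\mathrm{const}-\tfrac12\big|\xi_1-(\sgn\ell_c)\,\xi_2\big|+O(1). \]
Call the main term $F_0$.
The table in Section~\ref{section: intro} says precisely that $\theta=(\partial_2F_0,-\partial_1F_0)$ for a vertex and $\theta=-\nabla F_0$ for a face.
So on $nS_c$, up to additive constants and $O(1)$, the functions $U$ and $\psi$ have the asserted form.

\smallskip\noindent\emph{The exterior.}
Let $B':=[-r,r]^2$, where $r=n/4+O(1)$ is an integer large enough that \eqref{equation: rigid} holds on all edges with an endpoint outside $B'$.
On those edges $t=0$, and the net flow $f:=g+\frac12$ takes values in $\{0,1\}$.
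If $f=1$ on an edge starting west or south of $B'$, then conservation lets us trace the flow backward forever by steps to the west and south.
This contradicts Lemma~\ref{lemma: far}.
So $f=0$ there, as required.

Let $\mathcal X$ be the set of faces outside $B'$ with both coordinates greater than $-r-1$, except those west or south of the northeast quadrant at $(-r,-r)$ that touch $B'$ along an edge or at its southwest corner.
This is an L-shaped set, bounded by the top and right sides of $B'$ and by two rays.
On it, $\Phi:=\psi+(x_2-x_1)/2$ is a stream function of $f$.
Normalize $\Phi$ to be $0$ on the bottom ray.
Then $\Phi=n$ on the left ray and far to the north, and $0\le\Phi\le n$.
Put
\[ H(x):=\min\big\{n,\ x_2+\tfrac n4+(\tfrac n4-x_1)_+\big\}. \]
By Lemma~\ref{lemma: sides}, $\Phi=H+O(1)$ on the whole boundary of $\mathcal X$.
Both $\Phi$ and $H$ increase by an amount in $[0,1]$ in each step north or west.
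Walking straight south to the boundary gives $\Phi\le H+O(1)$.

For the lower bound, Lemma~\ref{lemma: clockwise} provides from each face of $\mathcal X$ a step that lowers $\psi$ by $\frac12$.
Such a step either goes south or east and lowers $\Phi$ by $1$, or goes north or west and preserves $\Phi$.
In both cases $\Phi-H$ does not increase.
A sequence of such steps contains at most $n$ of the first kind.
So it reaches the boundary of $\mathcal X$ or the far north, where $\Phi=n\ge H$.
Thus $\Phi\ge H-O(1)$.
The flow with stream function $H$ is $(1,0)$ on the half-strip, $(1,1)$ on the triangle, and zero elsewhere.
This agrees with $\theta+(\frac12,\frac12)$.

\smallskip\noindent\emph{Gluing.}
The functions $U(n\,\cdot)/n$ are uniformly Lipschitz away from $o$.
By the above, every subsequential limit vanishes outside $Q$ and has gradient $-P$.
This determines the limit $W$.
The difference $U-nW(\cdot/n)$ has bounded increments on $\{|x|_\infty\ge\delta n\}$, and bounded oscillation on each of the finitely many regions that meet this set.
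Hence it is bounded there.
The argument for $\psi$ is the same.
\end{proof}

\subsection{Removing the error}

Fix $\delta>0$.
Call a height $s$ \emph{regular} if $|s|\ge\delta n$ and $s$ is at distance at least $C_1$ from $n\Zc$.
Here $C_1$ is a sufficiently large constant.

\begin{proposition}\label{proposition: concave}
Let $F$ be either $\psi$ (on faces) or $-U$ (on vertices).
If $x$ is at a regular height, then
\[ \Delta(x):=F(x+\eb_2)+F(x-\eb_2)-2F(x)\le0. \]
The same holds with the coordinates exchanged.
\end{proposition}

\begin{proof}
Since $(\hat U,g)$ and $(U,\hat g)$ are solutions, every directed edge satisfies
\begin{equation}\label{equation: caps}
g\le\lfloor\hat t\,\rfloor+\tfrac12,\qquad t\le\lfloor\hat g+\tfrac12\rfloor.
\end{equation}
These inequalities bound the drop $F(x)-F(x')$ in each step $x\to x'$ between neighbors.
Call the bound the \emph{cap} of the step, and call the step \emph{tight} if the cap is attained.

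Near a regular height, caps are invariant under unit vertical shifts.
Indeed, by Lemma~\ref{lemma: local} such a shift does not change which rectangle of Proposition~\ref{proposition: dual} contains an edge.
It changes only the fractions $(z_2-m^c_2)/\lambda_c^2$.
These stay strictly between $-\frac12$ and $\frac12$, so the integer parts in \eqref{equation: caps} are unaffected.

We claim that an infinite self-avoiding path of tight steps starts at $x$.
Otherwise the set $\mathcal A$ reachable from $x$ by tight steps is finite.
If $F=\psi$, then $g\le\hat t-\frac12$ on each boundary edge of $\mathcal A$, directed with $\mathcal A$ on its left.
The outer boundary of the connected set of faces $\mathcal A$ is a simple cycle.
Since $\hat t$ is a gradient, the clockwise sum of $g$ around this cycle is at least half its length, contrary to Lemma~\ref{lemma: clockwise}.
If $F=-U$, then $t=\hat g-\frac12$ on each edge entering $\mathcal A$.
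So $(U-\one_{\mathcal A},\hat g)$ is a solution, contrary to the minimality of $U$.
This proves the claim.

Let $v$ be at a regular height.
If a horizontal step $v\to v'$ is tight, comparing it with its two vertical shifts gives $\Delta(v)\le\Delta(v')$.
If a vertical step $v\to v\pm\eb_2$ is tight, comparing it with the step $v\mp\eb_2\to v$ gives $\Delta(v)\le0$.
So we are done unless the tight path is a horizontal ray.
In that case $\Delta=0$ far along the ray by Lemma~\ref{lemma: far}, except possibly when $F=\psi$ and the ray heads east.
But far away, an eastward step of $\psi$ has drop $-\frac12$ and cap $\frac12$, so it is not tight.

With the coordinates exchanged the proof is the same, and the second difference vanishes far along both vertical rays.
\end{proof}

\begin{proposition}\label{proposition: exact}
For every $\delta>0$ there is a constant $C_2$ with the following property for large $n$.
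Suppose that $|x_2|\ge\delta n$, and that $x$ is at distance at least $C_2$ from the horizontal lines and the diagonals of $n\Nc$.
Then, within distance $3$ of $x$,
\begin{enumerate}
\item $g=P_1+\theta_1$ on horizontal edges and $t=P_2$ on vertical edges, where the right sides are evaluated at $x/n$;
\item $\eps$ is invariant under unit vertical shifts.
\end{enumerate}
The same holds with the coordinates exchanged.
\end{proposition}

\begin{proof}
Within distance $C_2/2$ of $x$, the piecewise affine functions $n\Psi(\cdot/n)$ and $nW(\cdot/n)$ are continuous and have creases only along vertical lines.
So their vertical derivatives are constant there.
On a column in this neighborhood, $\psi$ is concave by Proposition~\ref{proposition: concave}, applied with $\delta/2$.
It is also within $O(1)$ of an affine function with slope $P_1+\theta_1$, and its increments differ from this slope by integers.
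If one increment near $x$ were too large, then all the increments below it would be too large.
If one were too small, then all those above it would be too small.
For large $C_2$, either case contradicts the $O(1)$ bound.
The same argument applies to $-U$, and (i) follows.

Since $\dv g=0$ near $x$ and $g$ is constant on horizontal edges, $g$ is invariant under vertical shifts on vertical edges as well.
Since $t$ is a gradient and is constant on vertical edges, $t$ is invariant under vertical shifts on horizontal edges as well.
This proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem: pattern}]
Let $x$ be as in the theorem, with $C$ much larger than $C_2$, and let $d:=\rho_\infty(x/n)$.
Applying Proposition~\ref{proposition: exact} in both directions gives $\eps=\theta_k$ on the edges at $x$ parallel to $\eb_k$.
So the two edges leaving $x$ with $\eps=\frac12$ point in the directions $d$ and $d^\perp$.
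By Proposition~\ref{proposition: network}, $\rho(x)\in\{d,d^\perp\}$.

Call a vertex $v$ \emph{bad} if $\rho(v)=d^\perp$ and $\eps(v\to v+d)=\frac12$.
We must show that $x$ is not bad, so suppose that it is.
We first show that badness propagates along the ray $x,\,x+d^\perp,\,x+2d^\perp,\dots$ for as long as this ray stays at distance at least $C_2$ from the diagonals of $n\Nc$.

Take $d$ to be south, so that $d^\perp$ is west.
The other cases are obtained by rotating the picture and shifting all labels by a constant.
Let $v$ be a bad vertex of the ray, and let $v':=v-\eb_1$.
Subtract a multiple of $4$ from all reduced labels so that those at $v$ are $3,4,5,6$ for south, east, north, and west.
We use \eqref{equation: reduced} repeatedly.
The north label at $v-\eb_2$ is $1$, so its west label is at most $2$.
The edge $v\to v'$ has $\eps=\frac12$, and so does its downward shift, by Proposition~\ref{proposition: exact}(ii).
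Hence the east label at $v'$ is $4$, and the east label at $v'-\eb_2$ is at most $0$.
It follows that the south label at $v'$ is at least $3$, and that the north label at $v'-\eb_2$ is at most $1$.
These two labels differ by $\pm2$, so they equal $3$ and $1$, and $\eps(v'\to v'-\eb_2)=\frac12$.

The south label at $v'$ is not the largest one, so $\rho(v')$ is not south.
It is not east, because $\eps(v'\to v)=-\frac12$.
It is not north, because $\eps(v'\to v'+\eb_2)=-\frac12$ by Proposition~\ref{proposition: exact}(ii).
So $v'$ is bad.

The whole ray cannot be bad, whichever direction $d$ is.
Indeed, far away no rotor points west or north, every northward edge has $\eps=-\frac12$, and so does every eastward edge far to the south.
Therefore the ray comes within distance $C_2$ of a diagonal.
Since $x$ is at distance at least $C$ from $n\Nc$, this happens far from the ends of the diagonal.
Moreover, the preceding $C/2$ vertices of the ray are bad, and they lie in a single set of constant $\rho_\infty$ adjacent to that diagonal.

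At these vertices $\eps=\frac12$ on the edges in the directions $d$ and $d^\perp$.
Sum $\eps=g-t$ over the edges in each of the two directions.
By Propositions~\ref{proposition: approximation} and~\ref{proposition: exact}(i), each sum is within $O(1)$ of the value given by $\theta$.
For large $C$, this forces $\theta=(d+d^\perp)/2$, and hence $\rho_\infty=d$, on that set.
But the definition of $\rho_\infty$ shows that a set with direction $d$ always lies on the $d^\perp$ side of its diagonal.
Moving in direction $d^\perp$ then leads away from the diagonal, which is a contradiction.
\end{proof}

\section{Proof of Theorem~\ref{theorem: visits}}

We first identify the function $W$ of Proposition~\ref{proposition: approximation}.

\begin{proposition}\label{proposition: formula}
We have $W(z)=\frac14a(P(z))-P(z)\cdot z$ for all $z\ne o$.
\end{proposition}

\begin{proof}
Both sides vanish outside $Q$ and have gradient $-P$.
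So it suffices to show that the right side is continuous.
Write $L_p(z):=\frac14a(p)-p\cdot z$.
If $p$ and $p'$ are the endpoints of an edge $b$ parallel to $\eb_k$, then $L_p=L_{p'}$ on the line $z_k=J(b)$.

Let $\Sigma$ and $b$ be as in Lemma~\ref{lemma: sides}.
On each side of $\Sigma$, the value of $P$ is an endpoint of $b$.
This is clear for the region of a vertex.
For the region of a face, $P$ is a vertex of that face, and Lemma~\ref{lemma: sides} identifies its coordinate along $\Sigma$.
Hence the right side is continuous across $\Sigma$.

Now consider an end of the diagonal of a square $S_q$.
One triangle contains the vertical side through this point, and the other contains the horizontal side.
The two corresponding edges of $q$ have a common endpoint $p$, so both triangles give the value $L_p$ at this point.
The two affine functions thus agree at both ends of the diagonal, and hence along it.
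\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem: visits}]
Recall that $u=4U+\alpha+1$.
By \eqref{equation: reduced}, $\alpha$ changes by at most $5$ between neighbors.

Suppose that $x$ and $x'$ are neighbors to which Theorem~\ref{theorem: pattern} applies, and let $d$ be their common rotor direction.
We claim that $\alpha(x)=\alpha(x')$.
If $x'=x+d$, this follows from the definition of $\alpha$.
If $x'=x+d^\perp$, then $\eps(x\to x')=\frac12$, and \eqref{equation: reduced} reads $2=(\alpha(x)+3)-(\alpha(x')+1)$.

Consider a row with $|x_2|\ge\delta n$ at distance at least $C$ from the horizontal lines of $n\Nc$.
Theorem~\ref{theorem: pattern} applies to all but $O(1)$ of its vertices with $|x_1|\ge\delta n$, and $\alpha\in\{-1,0\}$ far out in both directions.
So $\alpha=O(1)$ on these vertices.
Every vertex with $|x_1|,|x_2|\ge\delta n$ is within distance $O(1)$ of one of them.
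Part (i) now follows from Propositions~\ref{proposition: approximation} and~\ref{proposition: formula}.
We also get $|\alpha(o)|\le10\delta n+O(1)$ for every $\delta>0$, and so
\[ u_n(o)=4U(o)+o(n). \]

To estimate $U(o)$, let $j_k$ be the value of $J$ on the edge from $(k,0)$ to $(k+1,0)$.
By \eqref{equation: kernel}, $j_k=\frac1{2\pi k}+O(k^{-2})$.
So there are arbitrarily large $k$ for which $\ell_{(k,0)}=j_k-j_{k-1}$ is nonzero.
For such $k$, the square $S_{(k,0)}$ is symmetric about the horizontal axis and contains $(j_k,0)$.
Apply Propositions~\ref{proposition: green}, \ref{proposition: approximation}, and~\ref{proposition: formula} at $x:=(\lfloor nj_k\rfloor,0)$.
For fixed $k$ and $n\to\infty$, they give
\begin{align*}
\frac{4U(o)}{n}&=a((k,0))-4kj_k+a(x)+O(1/k)+o(1)\\
&=\frac2\pi\Big(\log k-1+\log\frac{n}{2\pi k}+2\gamma+\log8\Big)+O(1/k)+o(1),
\end{align*}
where the constant in $O(1/k)$ is absolute.
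Letting $k\to\infty$ proves the formula for $u_n(o)$.

Finally, regard each departure from $o$ as the release of a new particle.
The $n$-th escape is then made by particle number $u_n(o)$, so $I(N)=\max\{n\mid u_n(o)\le N\}$.
Inverting the formula for $u_n(o)$ gives the formula for $I(N)$.
\end{proof}

\section{Open problems}

\begin{enumerate}
\item Can $\Nc$ be replaced in Theorem~\ref{theorem: pattern} by the union of the boundaries of the sets on which $\rho_\infty$ is constant?

Our proof leaves open the possibility of thin defects along the extensions of the sides of the squares.

\item Determine the order of the error term in Theorem~\ref{theorem: visits}(ii).

The main term equals $\frac12(x\log x+(2\gamma-1)x)$ at $x=4n/\pi$, which is half the main term in the Dirichlet divisor problem.

\item Is there a scaling limit for other periodic initial configurations, for other rotor mechanisms, or in higher dimensions?

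Dandekar and Dhar~\cite{DD14} predict tilings by rectangles for some configurations of period two.
Lemma~\ref{lemma: clockwise} and Proposition~\ref{proposition: network} rely on the rotors turning in the cyclic order of the plane.
\end{enumerate}

\begin{thebibliography}{PDDK96}

\bibitem[AH12]{AH12}
O.~Angel and A.~E. Holroyd.
Recurrent rotor-router configurations.
\emph{J. Comb.} 3 (2012), 185--194.

\bibitem[Ber08]{Ber08}
O.~Bernardi.
Tutte polynomial, subgraphs, orientations and sandpile model: new connections via embeddings.
\emph{Electron. J. Combin.} 15 (2008), R109.

\bibitem[BP26]{BP26}
A.~Bou-Rabee and Y.~Peres.
Eulerian walkers on $\Zb^2$ have range exponent $2/3$.
arXiv:2608.23545, 2026.

\bibitem[BSST40]{BSST40}
R.~L. Brooks, C.~A.~B. Smith, A.~H. Stone, and W.~T. Tutte.
The dissection of rectangles into squares.
\emph{Duke Math. J.} 7 (1940), 312--340.

\bibitem[BW18]{BW18}
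M.~Baker and Y.~Wang.
The Bernardi process and torsor structures on spanning trees.
\emph{Int. Math. Res. Not.} 2018, no.~16, 5120--5147.

\bibitem[Cha20]{Cha20}
S.~H. Chan.
A rotor configuration with maximum escape rate.
\emph{Electron. Commun. Probab.} 25 (2020).

\bibitem[DD14]{DD14}
R.~Dandekar and D.~Dhar.
Proportionate growth in patterns formed in the rotor-router model.
\emph{J. Stat. Mech.} (2014); arXiv:1312.6888.

\bibitem[FGLP14]{FGLP14}
L.~Florescu, S.~Ganguly, L.~Levine, and Y.~Peres.
Escape rates for rotor walks in $\Zb^d$.
\emph{SIAM J. Discrete Math.} 28 (2014), 323--334.

\bibitem[HP10]{HP10}
A.~E. Holroyd and J.~Propp.
Rotor walks and Markov chains.
In \emph{Algorithmic Probability and Combinatorics}, Contemp. Math. 520, 105--126. Amer. Math. Soc., 2010.

\bibitem[KPW00]{KPW00}
R.~W. Kenyon, J.~G. Propp, and D.~B. Wilson.
Trees and matchings.
\emph{Electron. J. Combin.} 7 (2000), R25.

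\bibitem[Law91]{Law91}
G.~F. Lawler.
\emph{Intersections of Random Walks}.
Birkh\"auser, 1991.

\bibitem[LL10]{LL10}
G.~F. Lawler and V.~Limic.
\emph{Random Walk: A Modern Introduction}.
Cambridge Univ. Press, 2010.

\bibitem[Min60]{Min60}
G.~J. Minty.
Monotone networks.
\emph{Proc. Roy. Soc. London Ser. A} 257 (1960), 194--212.

\bibitem[PDDK96]{PDDK96}
V.~B. Priezzhev, D.~Dhar, A.~Dhar, and S.~Krishnamurthy.
Eulerian walkers as a model of self-organized criticality.
\emph{Phys. Rev. Lett.} 77 (1996), 5079--5082.

\bibitem[PS13]{PS13}
W.~Pegden and C.~K. Smart.
Convergence of the Abelian sandpile.
\emph{Duke Math. J.} 162 (2013), 627--642.

\bibitem[Thu90]{Thu90}
W.~P. Thurston.
Conway's tiling groups.
\emph{Amer. Math. Monthly} 97 (1990), 757--773.

\bibitem[WLB96]{WLB96}
I.~A. Wagner, M.~Lindenbaum, and A.~M. Bruckstein.
Smell as a computational resource: a lesson we can learn from the ant.
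In \emph{Proc. 4th Israel Symposium on Theory of Computing and Systems}, 219--230, 1996.

\end{thebibliography}

\end{document}
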